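\documentclass[a4paper,10pt]{amsart}

\usepackage[american]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A sharp criterion for percolation on a stretched square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place the columns of the square lattice at positions $0=x_0<x_1<\cdots$ and open each edge $e$ independently with probability $p^{|e|}$, where $|e|$ is its length.
We prove that the critical point $p_c$ lies in $(0,1)$ if and only if $\mu=\limsup x_n/n$ is positive and finite.
In particular, when the spacings are i.i.d., a nontrivial phase transition occurs exactly when they have a finite mean. This answers a question of Hil\'ario, S\'a, Sanchis and Teixeira.
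We also show that $1/2<p_c^{\mu}/(1-p_c)<2$, and that both constants are optimal, already for i.i.d.\ spacings.
Combined with known results, the criterion determines all the i.i.d.\ stretchings in two directions that allow percolation.
The proof is a comparison with a layered Ising model.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:introduction}

This paper determines how much the square lattice can be stretched in the horizontal direction before bond percolation on it loses its phase transition.

\subsection{Setting and main results}

We work with the model of Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST}.
An \emph{environment} is a sequence $\Lambda=\{0=x_0<x_1<\cdots\}$ of real numbers, and its \emph{spacings} are $\xi_i=x_i-x_{i-1}$, $i\geq1$.
Think of $x_i$ as the position of the $i$-th column of the quadrant $\Z_+^2$, where $\Z_+=\{0,1,\dots\}$, so that vertical edges have length one and the edges between columns $i-1$ and $i$ have length $\xi_i$.
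For $p\in[0,1]$, let $\PP^\Lambda_p$ be the law under which the edges of $\Z^2_+$ are open independently, with probabilities
\begin{equation}
\label{e:model}
p_e=\begin{cases}
p,&\text{if } e=\{(i,j),(i,j+1)\},\\
p^{\xi_i},&\text{if } e=\{(i-1,j),(i,j)\}.
\end{cases}
\end{equation}
Let $\{o\leftrightarrow\infty\}$ be the event that the open cluster of $o=(0,0)$ is infinite, and set
\[
p_c(\Lambda):=\inf\big\{p\in[0,1];\ \PP^\Lambda_p(o\leftrightarrow\infty)>0\big\}.
\]

Suppose that the spacings are i.i.d.\ copies of a positive random variable $\xi$.
The main theorem of \cite{HSST} gives $p_c\in(0,1)$ when $\EE(\xi^\eta)<\infty$ for some $\eta>1$, and the authors ask whether the first moment is the true dividing line.
The journal version of that paper shows that $p_c=1$ when $\EE(\xi)=\infty$.
The weakest sufficient condition that we know of is due to Guedes, Lima, S\'a and Sanchis \cite{GLSS}, who require
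\[
\EE\big(\xi\, e^{c\sqrt{\log \xi}}\,\one_{\{\xi\geq1\}}\big)<\infty\quad\text{for some } c>8\sqrt{\log 96}.
\]
Our first result closes the remaining gap. It needs no independence and no rate of mixing.

\begin{theo}
\label{t:random}
Let $\{\xi_i\}_{i\geq1}$ be an i.i.d., or more generally a stationary and ergodic, sequence of positive random variables.
Then $p_c(\Lambda)$ is almost surely equal to a constant $p_c$, and
\[
p_c\in(0,1)\quad\text{if and only if}\quad \EE(\xi_1)<\infty.
\]
\end{theo}

Randomness plays no role in this dichotomy. It follows from a criterion that applies to every environment, and which also locates the critical point.

\begin{theo}
\label{t:deterministic}
Let $\Lambda$ be any environment, $p_c=p_c(\Lambda)$ and $\mu=\limsup_{n} x_n/n$.
If $\mu=0$ then $p_c=0$, and if $\mu=\infty$ then $p_c=1$.
If $0<\mu<\infty$, then $p_c\in(0,1)$ and
\begin{equation}
\label{e:bounds}
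\frac12<\frac{1}{1+p_c}\ \leq\ \frac{p_c^{\,\mu}}{1-p_c}\ \leq\ \frac{2}{2-p_c}<2 .
\end{equation}
\end{theo}

In the setting of Theorem \ref{t:random} we have $\mu=\EE(\xi_1)$.
Solving \eqref{e:bounds} for large $\mu$ gives, uniformly in the environment,
\[
1-p_c=\frac{\log\mu-\log\log\mu+O(1)}{\mu}.
\]
When all the spacings are equal to $\mu$, the ratio $p_c^\mu/(1-p_c)$ is exactly $1$, by Kesten's theorem on anisotropic percolation \cite[Section 11.9]{Grimmett99}.
One might guess that this is always so.
The next result shows that $p_c$ is not a function of the mean, and that the constants $1/2$ and $2$ in \eqref{e:bounds} cannot be improved.

\begin{theo}
\label{t:optimal}
For every $\varepsilon>0$ there is a law of i.i.d.\ spacings for which $p_c^\mu/(1-p_c)>2-\varepsilon$, and another one for which $p_c^\mu/(1-p_c)<1/2+\varepsilon$.
Each of these laws is supported on two positive values.
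\end{theo}

Another problem raised in \cite{HSST} concerns lattices that are stretched in both directions.
We use the formulation of \cite{HSST2}.
Let $\{\xi^x_i\}_{i\in\Z}$ and $\{\xi^y_j\}_{j\in\Z}$ be two independent i.i.d.\ sequences with values in $\Z_+$.
Given these, open the edges of $\Z^2$ independently, $\{(i-1,j),(i,j)\}$ with probability $p^{1+\xi^x_i}$ and $\{(i,j-1),(i,j)\}$ with probability $p^{1+\xi^y_j}$.

\begin{theo}
\label{t:double}
In this model, the event $\{o\leftrightarrow\infty\}$ has positive probability (averaged over the environment) for some $p<1$ if and only if at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item one of $\xi^x_0,\xi^y_0$ is bounded and the other has a finite mean;
\item $\EE(e^{c\xi^x_0})$ and $\EE(e^{c\xi^y_0})$ are both finite for some $c>0$.
\end{enumerate}
\end{theo}

The case in which both variables are unbounded is due to Hoffman \cite{Hoffman} and to Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST2}.
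We supply the other case, which completes the classification.

Our method does not give the exact value of $p_c$, and it does not decide whether percolation occurs at $p_c$.

\subsection{Related work and motivation}

Percolation on stretched lattices was introduced by Jonasson, Mossel and Peres \cite{JMP}.
It belongs to a family of models in which the disorder is constant along lines.
The family also includes the contact process in a random environment of Bramson, Durrett and Schonmann \cite{BDS}, the brochette percolation of \cite{DHKS} and the oriented model of Kesten, Sidoravicius and Vares \cite{KSV}.
In two dimensions such models are usually treated by multiscale renormalization.
This is the approach of \cite{HSST,GLSS}, where something more than a first moment is needed to control the environment from one scale to the next.

We return instead to the oldest member of the family, the Ising model with columnar disorder of McCoy and Wu \cite{MW}.
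That model can be solved by free fermions, and it is well known in physics that its order is governed by a sum of logarithms of the couplings; see for instance \cite{Fisher}.
Peschel \cite{Peschel} found a closed formula for the surface magnetization of layered Ising systems, which is reviewed in \cite{IPT}; for magnetizations at corners see \cite{BPP}.
Section \ref{s:ising} is a self-contained derivation of the identities of this type that we need, and we claim no novelty for its method.
The algebra goes back to Kaufman \cite{Kaufman} and to Schultz, Mattis and Lieb \cite{SML}, and the operator $\Psi$ used there is a transfer matrix version of the edge zero mode of the quantum Ising chain \cite{Kitaev,Fendley}.

The Ising model is linked to percolation by Fortuin's comparison inequalities \cite{Fortuin}.
These are a standard tool for disordered ferromagnets \cite{ACCN,AKN,Newman}, where they typically serve to import results from percolation.
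Here we use them in the opposite direction.
The comparison changes the odds of each edge by a factor of at most two, however long the edge is.
The cost is therefore bounded for each column, and no moment beyond the first is needed to absorb it.

\subsection{A layered formulation}
\label{s:layered}

It is useful to let the vertical parameter depend on the column too.
Let $h=\{h_i\}_{i\geq1}$ and $v=\{v_i\}_{i\geq0}$ be sequences in $(0,1)$.
We write $\PP_{h,v}$ for independent percolation on the half-plane $\HH=\Z_+\times\Z$ in which the edges of the column $\Gamma_i=\{i\}\times\Z$ are open with probability $v_i$, and the edges between $\Gamma_{i-1}$ and $\Gamma_i$ with probability $h_i$.
The model \eqref{e:model} is the restriction to $\Z_+^2$ of the case $h_i=p^{\xi_i}$, $v_i=p$.
Define $\alpha_0=1$ and, for $n\geq1$,
\begin{equation}
\label{e:alphabeta}
\alpha_n:=\prod_{i=1}^n(1-v_{i-1})\,\frac{2-h_i}{h_i},
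\qquad
\beta_n:=\prod_{i=1}^n h_i\,\frac{1+v_{i-1}}{1-v_{i-1}}.
\end{equation}
The number $\beta_n$ is the expected number of open self-avoiding paths from $o$, stopped on reaching $\Gamma_n$, that never step to the left.
The number $\alpha_n$ has a similar meaning for dual paths.
We will see that, in a first moment or Peierls estimate for $\PP_{h,v}$, the paths that backtrack can be ignored.

\subsection{Overview of the paper}

In Section \ref{s:ising} we prove two identities for the boundary magnetizations of a layered Ising model.
In Section \ref{s:criteria} we turn them into criteria for the presence and for the absence of percolation under $\PP_{h,v}$.
Section \ref{s:crossings} contains an elementary crossing estimate, which is used only for Theorem \ref{t:optimal}.
Theorems \ref{t:random} and \ref{t:deterministic} are proved in Section \ref{s:proof1}, Theorem \ref{t:optimal} in Section \ref{s:proof2} and Theorem \ref{t:double} in Section \ref{s:proof3}.

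\section{The layered Ising model}
\label{s:ising}

The goal of this section is Lemma \ref{l:magnetization}, which is all that we need to know about Ising magnetizations.
Fix $n\geq1$ and numbers $s_0,\dots,s_{n-1},t_1,\dots,t_n\in(0,1)$.
For integers $c\leq d$, consider spins $\sigma_{i,j}\in\{-1,1\}$, with $0\leq i<n$ and $c\leq j\leq d$, and set $\sigma_{n,j}=1$.
Let $\langle\cdot\rangle_{c,d}$ be the expectation under the probability measure proportional to
\begin{equation}
\label{e:weight}
\prod_{j=c}^{d}\prod_{i=1}^{n}\big(1+t_i\sigma_{i-1,j}\sigma_{i,j}\big)\ \prod_{j=c}^{d-1}\prod_{i=0}^{n-1}s_i^{\one\{\sigma_{i,j}\neq\sigma_{i,j+1}\}}.
\end{equation}
This is a ferromagnetic Ising model with plus boundary condition on the right and free boundary condition on the other three sides.
Its couplings satisfy $\tanh J_e=t_i$ on horizontal edges and $e^{-2J_e}=s_i$ on vertical edges.
Define $a_0,\dots,a_n$ and $N>0$ by
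\begin{equation}
\label{e:aN}
a_0=1,\qquad t_ia_i=s_{i-1}a_{i-1},\qquad N^2=\sum_{i=0}^{n-1}(1-s_i^2)a_i^2+a_n^2 .
\end{equation}

\begin{lemma}
\label{l:magnetization}
The limits $m_i=\lim_{M\to\infty}\langle\sigma_{i,0}\rangle_{0,M}$ exist and satisfy
\begin{equation}
\label{e:corner}
\sum_{i=0}^{n-1}(1-s_i)\,a_i\,m_i+a_n=N.
\end{equation}
Moreover,
\begin{equation}
\label{e:surface}
\lim_{M\to\infty}\langle\sigma_{0,0}\rangle_{-M,M}=1/N .
\end{equation}
\end{lemma}

We prove this with the row-to-row transfer matrix.
Consider the space of real functions of a row configuration $\tau=(\tau_0,\dots,\tau_{n-1})\in\{-1,1\}^n$, with its standard inner product $(\cdot,\cdot)$.
For $0\leq i<n$, let $Z_i$ be the multiplication by $\tau_i$ and let $X_i$ be the operator that flips $\tau_i$.
Let $Z_n=I$.
These operators are symmetric and their squares are $I$.
Any two of them commute, except that $X_iZ_i=-Z_iX_i$.
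Put $U_i=Z_{i-1}Z_i$ and
\[
W=\prod_{i=1}^n(I+t_iU_i),\qquad V=\prod_{i=0}^{n-1}(I+s_iX_i).
\]
The matrix $W$ is diagonal, and $V(\tau,\tau')=\prod_i s_i^{\one\{\tau_i\neq\tau_i'\}}$.
Thus \eqref{e:weight} has one factor $W(\tau,\tau)$ for each row $\tau$, and one factor $V(\tau,\tau')$ for each pair of consecutive rows $\tau,\tau'$.
Finally, define
\[
A_i=X_0\cdots X_{i-1}Z_i\quad(0\leq i\leq n),\qquad B_i=X_iA_i\quad(0\leq i<n),
\]
and
\[
\Psi=\sum_{i=0}^{n}a_iA_i-\sum_{i=0}^{n-1}s_ia_iB_i .
\]

\begin{lemma}
\label{l:psi}
We have
\[
\Psi^2=N^2I,\qquad \Psi Z_0+Z_0\Psi=2I,\qquad V\Psi=\Psi^{\top}V,\qquad W\Psi^\top=\Psi W.
\]
\end{lemma}

\begin{proof}
Each $A_i$ is symmetric, with $A_i^2=I$.
For $i<j$, the only pair of factors of $A_i$ and $A_j$ that do not commute is $Z_i$, $X_i$, so that $A_iA_j=-A_jA_i$.
In the same way we see that
\begin{equation}
\label{e:commutation}
X_j\text{ and }U_j\text{ anticommute with }A_j\text{, and commute with }A_i\text{ for }i\neq j.
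\end{equation}
It follows that $B_i^\top=-B_i$, that $B_i^2=-I$, and that the $2n+1$ operators $A_i$, $B_i$ anticommute pairwise.
Since $A_0=Z_0$ and $a_0=1$, this gives the first two identities.

For the third one, write
\[
\Psi=a_nA_n+\sum_{i=0}^{n-1}a_i(I-s_iX_i)A_i,\qquad
\Psi^\top=a_nA_n+\sum_{i=0}^{n-1}a_i(I+s_iX_i)A_i .
\]
By \eqref{e:commutation}, $A_n$ commutes with $V$ and, for $i<n$,
\[
VA_i=\Big(\prod_{j\neq i}(I+s_jX_j)\Big)(I+s_iX_i)A_i,\qquad
A_iV=\Big(\prod_{j\neq i}(I+s_jX_j)\Big)(I-s_iX_i)A_i .
\]
Hence $V(I-s_iX_i)A_i=(I+s_iX_i)A_iV$.
Summing over $i$ we get $V\Psi=\Psi^\top V$.

For the last identity, note that $U_iA_i=Z_{i-1}X_0\cdots X_{i-1}=A_{i-1}X_{i-1}=-B_{i-1}$.
Using $s_{i-1}a_{i-1}=t_ia_i$, we can therefore group the terms in a second way:
\[
\Psi=A_0+\sum_{i=1}^{n}a_i(I+t_iU_i)A_i,\qquad
\Psi^\top=A_0+\sum_{i=1}^{n}a_i(I-t_iU_i)A_i .
\]
Now $A_0$ commutes with $W$, and \eqref{e:commutation} gives $W(I-t_iU_i)A_i=(I+t_iU_i)A_iW$ exactly as above.
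Thus $W\Psi^\top=\Psi W$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:magnetization}]
The matrix $T=WV$ has positive entries.
By the Perron--Frobenius theorem, its leading eigenvalue $\lambda$ is simple and has a positive eigenvector $f$, and $\lambda^{-M}T^MW\one$ converges to a positive multiple of $f$.
Lemma \ref{l:psi} yields $T\Psi=W\Psi^\top V=\Psi T$.
Hence $\Psi f=N'f$ for some real number $N'$, and $N'=\pm N$ because $\Psi^2=N^2I$.

Under $\langle\cdot\rangle_{0,M}$, the law of row $0$ is proportional to $T^MW\one$.
So $m_i$ exists and equals $(Z_i\one,f)/(\one,f)$.
Since $A_i\one=Z_i\one$ and $B_i\one=-Z_i\one$, we have
\[
N'(\one,f)=(\Psi^\top\one,f)=\sum_{i=0}^{n-1}(1-s_i)a_i(Z_i\one,f)+a_n(\one,f).
\]
The magnetizations $m_i$ are nonnegative, for instance by \eqref{e:ES} below.
Therefore $N'=N$, and \eqref{e:corner} follows.

Under $\langle\cdot\rangle_{-M,M}$, the law of row $0$ is proportional to the pointwise product of $T^MW\one$ and $VT^{M-1}W\one$.
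So the limit in \eqref{e:surface} exists and equals $(\tilde f,Z_0f)/(\tilde f,f)$, where $\tilde f=Vf$.
By Lemma \ref{l:psi}, $\Psi^\top\tilde f=V\Psi f=N\tilde f$, and consequently
\[
2(\tilde f,f)=\big(\tilde f,(\Psi Z_0+Z_0\Psi)f\big)=2N(\tilde f,Z_0f).
\]
This proves \eqref{e:surface}.
\end{proof}

\section{The comparison scheme}
\label{s:comparison}

In this section we go back to independent percolation.
We first derive the two criteria on which all of our theorems rest, and then prove a lower bound for crossing probabilities.

\subsection{Criteria for percolation}
\label{s:criteria}

Let $G_{c,d}$ be the graph obtained from the box $\{0,\dots,n\}\times\{c,\dots,d\}$ by deleting the edges of $\Gamma_n$ and identifying its sites in $\Gamma_n$ to a single vertex $\partial$.
The random-cluster measure $\phi_{c,d}$ associated with \eqref{e:weight} gives a bond configuration $\omega$ on $G_{c,d}$ a probability proportional to
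\[
2^{k(\omega)}\prod_e r_e^{\omega(e)}(1-r_e)^{1-\omega(e)},
\]
where $k(\omega)$ is the number of clusters and $r_e=1-e^{-2J_e}$.
We use two classical facts, for which we refer to \cite[Chapters 1 and 3]{Grimmett06}.
The first is that
\begin{equation}
\label{e:ES}
\langle\sigma_{i,j}\rangle_{c,d}=\phi_{c,d}\big((i,j)\leftrightarrow\partial\big).
\end{equation}
The second is that $\phi_{c,d}$ is stochastically smaller than independent percolation with parameters $r_e$, and stochastically larger than independent percolation with parameters $r_e/(2-r_e)$.
Indeed, these are the two possible values for the conditional probability that $e$ is open, given all the other edges.
In our notation,
\begin{equation}
\label{e:parameters}
\Big(\frac{r_e}{2-r_e},\ r_e\Big)=
\begin{cases}
\big(t_i,\ \frac{2t_i}{1+t_i}\big),&\text{if $e$ joins $\Gamma_{i-1}$ to $\Gamma_i$,}\\[3pt]
\big(\frac{1-s_i}{1+s_i},\ 1-s_i\big),&\text{if $e$ lies in $\Gamma_i$.}
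\end{cases}
\end{equation}

Recall the definition of $\alpha_n$ and $\beta_n$ in \eqref{e:alphabeta}.

\begin{lemma}
\label{l:presence}
If $\sum_n\alpha_n<\infty$, then $\PP_{h,v}(o\leftrightarrow\infty\text{ in }\Z_+^2)>0$.
\end{lemma}

\begin{proof}
Take $s_i=1-v_i$ and $t_i=h_i/(2-h_i)$.
Then $a_i=\alpha_i$ and, by \eqref{e:parameters}, the $r_e$ are the parameters of $\PP_{h,v}$.
The upper comparison and \eqref{e:ES} give, for $i<n$,
\[
m_i\leq\theta_{i,n}:=\PP_{h,v}\big((i,0)\leftrightarrow\Gamma_n\text{ in }\Z_+^2\big).
\]
Since $N^2\geq 1-s_0^2\geq v_0^2$, it follows from \eqref{e:corner} that
\[
\sum_{i=0}^{n-1}\alpha_i\theta_{i,n}+\alpha_n\geq v_0\quad\text{for every } n\geq1 .
\]
As $n\to\infty$, $\theta_{i,n}$ decreases to a limit $\theta_i\leq\PP_{h,v}((i,0)\leftrightarrow\infty\text{ in }\Z^2_+)$.
By dominated convergence, $\sum_i\alpha_i\theta_i\geq v_0$, so that $\theta_i>0$ for some $i$.
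The segment from $o$ to $(i,0)$ is open with positive probability, and the FKG inequality finishes the proof.
\end{proof}

\begin{lemma}
\label{l:absence}
For every $n\geq1$ we have $\PP_{h,v}(o\leftrightarrow\Gamma_n)\leq\beta_n$.
If $\liminf_n\beta_n=0$, then $\PP_{h,v}$-almost surely there is no infinite cluster in $\HH$.
\end{lemma}

\begin{proof}
This time take $s_i=(1-v_i)/(1+v_i)$ and $t_i=h_i$.
Then $a_n=1/\beta_n$, and the parameters of $\PP_{h,v}$ are the numbers $r_e/(2-r_e)$.
By the lower comparison, \eqref{e:ES} and \eqref{e:surface},
\[
\PP_{h,v}(o\leftrightarrow\Gamma_n)\leq\lim_{M\to\infty}\phi_{-M,M}(o\leftrightarrow\partial)=\frac1N\leq\frac1{a_n}=\beta_n .
\]
Almost surely, the strip $\{0,\dots,n\}\times\Z$ has levels, both above and below $o$, at which all of its vertical edges are closed.
So an infinite cluster containing $o$ has to meet every $\Gamma_n$, and this has probability at most $\liminf_n\beta_n$.
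If $o$ does not percolate, then by the FKG inequality no other site does.
\end{proof}

\subsection{Crossing events}
\label{s:crossings}

Fix an integer $R\geq1$.
A \emph{staircase with $k$ steps} is a path in $\Z^2$ that repeats $k$ times the following move: go up or down by at most $R$ units, possibly zero, and then go one unit to the right.
For $t,u\in(0,1)$ let
\[
\rho(t,u,R):=t(1-t)^{2R}\sum_{|y|\leq R}u^{|y|}.
\]

\begin{lemma}
\label{l:staircase}
Open the horizontal edges of $\Z^2$ with probability $t$ and the vertical ones with probability $u$, independently, and write $\rho=\rho(t,u,R)$.
\begin{enumerate}[label=(\alph*)]
\item With probability at least $\rho^k$, there is an open staircase with $k$ steps starting at $o$. In particular $\rho\leq1$.
\item With probability at least $\rho^{2\ell}/(2\ell R+1)$, there is an open staircase from $o$ to $(2\ell,0)$. Any such staircase stays within distance $\ell R$ of the horizontal axis.
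\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\{-R,\dots,R\}^k$, let $E_y$ be the event that the staircase from $o$ with vertical displacements $y_1,\dots,y_k$ is open and that, at each step, the $2R$ other horizontal edges that this step could have used are closed.
These events are disjoint, and $\PP(E_y)=\prod_{i}t(1-t)^{2R}u^{|y_i|}$.
Summing over $y$ proves (a).

The numbers $\PP(E_y)/\rho^k$ form the law of the first $k$ increments of a symmetric random walk $S$.
As $S_\ell$ takes at most $2\ell R+1$ values, the Cauchy--Schwarz inequality gives
\[
P(S_{2\ell}=0)=\sum_zP(S_\ell=z)^2\geq\frac1{2\ell R+1}.
\]
This proves the bound in (b).
The last claim holds because every point of the staircase is within $\ell$ steps of one of its ends.
\end{proof}

\section{Proof of Theorems \ref{t:random}--\ref{t:double}}

The first two theorems follow at once from Lemmas \ref{l:presence} and \ref{l:absence}.
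For the other two, we apply the same lemmas to rescaled lattices and to the dual lattice.

\subsection{Proof of Theorems \ref{t:random} and \ref{t:deterministic}}
\label{s:proof1}

\begin{proof}[Proof of Theorem \ref{t:deterministic}]
Fix $p\in(0,1)$ and take $h_i=p^{\xi_i}$, $v_i=p$.
Then $\beta_n=p^{x_n}\big(\frac{1+p}{1-p}\big)^n$, so that $\liminf_n\beta_n^{1/n}=p^\mu\,\frac{1+p}{1-p}$, with the convention $p^\infty=0$.
By Lemma \ref{l:absence},
\begin{equation}
\label{e:sub}
\PP^\Lambda_p(o\leftrightarrow\infty)=0\quad\text{if}\quad \frac{p^\mu}{1-p}<\frac1{1+p}.
\end{equation}

Next, $\alpha_n=(1-p)^n\prod_{i=1}^n(2p^{-\xi_i}-1)$.
The function
\[
z\mapsto\log(2p^{-z}-1)=z\log(1/p)+\log(2-p^z)
\]
is increasing and concave on $[0,\infty)$.
Jensen's inequality gives $\alpha_n^{1/n}\leq(1-p)(2p^{-x_n/n}-1)$, and hence $\limsup_n\alpha_n^{1/n}\leq(1-p)(2p^{-\mu}-1)$ when $\mu<\infty$.
If this bound is smaller than $1$, then Lemma \ref{l:presence} applies. That is,
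\begin{equation}
\label{e:super}
\PP^\Lambda_p(o\leftrightarrow\infty)>0\quad\text{if}\quad \frac{p^\mu}{1-p}>\frac2{2-p}.
\end{equation}

The condition in \eqref{e:sub} holds for all $p\in(0,1)$ when $\mu=\infty$, and the one in \eqref{e:super} holds for all $p\in(0,1)$ when $\mu=0$.
When $0<\mu<\infty$, the former holds for $p$ near $0$ and the latter for $p$ near $1$.
Since $\PP^\Lambda_p(o\leftrightarrow\infty)$ is nondecreasing in $p$, we get $p_c\in(0,1)$.
Both conditions are open in $p$, so neither can hold at $p_c$. This is \eqref{e:bounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:random}]
Let $\Lambda'$ be the environment with spacings $\xi_2,\xi_3,\dots$
Its lattice is obtained from that of $\Lambda$ by deleting the first column, so $p_c(\Lambda)\leq p_c(\Lambda')$ by the FKG inequality.
These two random variables have the same law, and hence they are almost surely equal.
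By ergodicity, $p_c(\Lambda)$ is almost surely constant.
Birkhoff's theorem gives $x_n/n\to\EE(\xi_1)\in(0,\infty]$ almost surely, and we conclude by Theorem \ref{t:deterministic}.
\end{proof}

\subsection{Proof of Theorem \ref{t:optimal}}
\label{s:proof2}

We may assume that $\varepsilon<1$.
The function $p\mapsto p^\mu/(1-p)$ is increasing.
It is therefore enough to exhibit a law and a value of $p$ with $p^\mu/(1-p)>2-\varepsilon$ for which there is no percolation, and a law and a value of $p$ with $p^\mu/(1-p)<1/2+\varepsilon$ for which there is percolation.
In the first example the rare spacings are very long, and in the second they are very short.
Lemmas \ref{l:presence} and \ref{l:absence} will be applied to a rescaled lattice with one column for each rare spacing, which makes the factor two lost in the comparison negligible.

\begin{proof}[Proof of Theorem \ref{t:optimal} (The constant $2$)]
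Since $\sum_{y\in\Z}(1-w)^{|y|}=(2-w)/w$, we can fix $w\in(0,1)$ and $R$ such that $\sum_{|y|\leq R}(1-w)^{|y|}>(2-\varepsilon)/w$.
Then we can fix $p$ close to $1$ and an integer $\ell$ large, so that
\[
\tilde\rho:=\frac{\rho(1-p,1-w,R)}{(2\ell R+1)^{1/(2\ell)}}>\frac{(2-\varepsilon)(1-p)}{w}.
\]
Note that $\tilde\rho<1$.
Define $z_0,z_1>0$ by $p^{z_0}=w$ and $p^{z_1}=(2-\varepsilon)(1-p)/w$, so that $p^{z_1}<\tilde\rho$.
For a small $\delta>0$, let $\xi=z_0$ with probability $1-\delta$ and $\xi=z_1/\delta$ with probability $\delta$.
Then $\mu<z_0+z_1$, and therefore $p^\mu/(1-p)>2-\varepsilon$.

The long spacings split the quadrant into vertical strips, numbered $0,1,\dots$ from the left.
The numbers $k_0,k_1,\dots$ of columns in these strips are i.i.d.\ geometric with mean $1/\delta$.
Let $H=2\ell R+1$.
For $j\geq1$, say that strip $i$ is \emph{cut at level $j$} if there is a dual path that
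\begin{itemize}
\item crosses only closed edges of the strip, and crosses each of its columns exactly once;
\item crosses the first and the last column at height $jH-1/2$;
\item stays within distance $\ell R$ of that height.
\end{itemize}
These events are independent for different pairs $(i,j)$.
Inside a strip, horizontal dual edges are present with probability $1-p$ and vertical ones with probability $1-w$.
Write $k_i-1=2\ell m+r$ with $0\leq r<2\ell$.
A cut can be built from one horizontal dual edge, followed by $m$ dual staircases as in Lemma \ref{l:staircase}(b) and by $r$ more horizontal dual edges.
So it has probability at least $(1-p)^{2\ell}\tilde\rho^{\,k_i}$.

Define a rescaled configuration on $\Z_+^2$ as follows.
The edge $\{(i,j-1),(i,j)\}$ is closed if and only if strip $i$ is cut at level $j$.
The edge $\{(i-1,j),(i,j)\}$ is open if and only if one of the $H$ long edges between strips $i-1$ and $i$ at heights in $[jH,(j+1)H)$ is open.
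Given $\Lambda$, its law is the restriction of some $\PP_{h,v}$ with
\[
h_i\leq Hp^{z_1/\delta},\qquad 1-v_i\geq(1-p)^{2\ell}\tilde\rho^{\,k_i}.
\]
To each site in the first or last column of strip $i$, with height in $[jH,(j+1)H)$, assign the rescaled site $(i,j)$.
An open path inside a strip cannot cross a cut.
Hence, if two such sites are connected in the original configuration, then their rescaled sites are connected as well.
As there is almost surely no infinite cluster within finitely many strips, it suffices to show that the rescaled configuration does not percolate.
By the law of large numbers, for almost every $\Lambda$,
\[
\limsup_{n\to\infty}\frac1n\log\beta_n\leq\log\frac{2H}{(1-p)^{2\ell}}+\frac1\delta\log\frac{p^{z_1}}{\tilde\rho}.
\]
The right-hand side is negative for small $\delta$, and Lemma \ref{l:absence} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:optimal} (The constant $1/2$)]
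Fix $K$ large and then $\eta\in(0,1/2)$ small, so that $\rho_0:=2\eta(1-e^{-K})e^{-2K\eta}$ satisfies $\eta/\rho_0<1/2+\varepsilon$.
Fix also $\gamma>\log(1/\rho_0)>0$ with $\eta e^\gamma<1/2+\varepsilon$.
The remaining parameters depend on a small $\delta>0$:
\begin{gather*}
q=e^{-\gamma/\delta},\qquad p=1-q,\qquad t=\eta q,\\
R=\lceil K/q\rceil,\qquad M=\lceil\delta^{-2}\rceil,\qquad H=2MR+1.
\end{gather*}
As $\delta\to0$, we have $\rho:=\rho(t,p,R)\to\rho_0$ and $Hq=O(\delta^{-2})$.
Define $z_0>z_1>0$ by $p^{z_0}=t$ and $p^{z_1}=1-q^2$, and let $\xi=z_0$ with probability $1-\delta$ and $\xi=z_1$ with probability $\delta$.
For small $\delta$,
\[
\frac{p^\mu}{1-p}\leq\frac{t^{1-\delta}}{q}=\eta^{1-\delta}e^{\gamma}<\frac12+\varepsilon .
\]

Let $n_0$ be the first index $n$ with $\xi_n=z_1$, and let $n_i$ be the first such index with $n\geq n_{i-1}+2$.
\emph{Ladder $i$} consists of the columns $n_i-1$ and $n_i$ and of the horizontal edges between them, which we call rungs.
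Ladders $i-1$ and $i$ are separated by $k_i=n_i-n_{i-1}-1$ spacings, and the $k_i$ are i.i.d.\ geometric with mean $1/\delta$.
By monotonicity, we may assume that every horizontal edge other than a rung is open with probability exactly $t$.

We now define a rescaled site-bond model on $\Z_+^2$.
The site $(i,j)$ is \emph{good} if, for every integer $y\in[jH,(j+1)H)$, the rung of ladder $i$ at height $y$ is open, and so is at least one of the two edges of that ladder between heights $y$ and $y+1$.
A site fails to be good with a probability $\kappa\leq2Hq^2$, so that
\begin{equation}
\label{e:kappa}
\log\kappa\leq-\gamma/\delta+O\big(\log(1/\delta)\big).
\end{equation}
All vertical bonds are good.
The bond $\{(i-1,j),(i,j)\}$ is good if ladders $i-1$ and $i$ are joined by an open path that stays at heights in $[jH,(j+1)H)$ and uses no edge of any ladder.
Call its probability $g(k_i)$.
Given $\Lambda$, these events are all independent, and an infinite self-avoiding path of good sites and good bonds produces an infinite cluster in the original lattice.

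A straight path gives $g(k)\geq t^k$ for every $k$.
For $k\leq M$ we can do better.
With probability at least $c:=1-e^{-2K\eta}$, one of the $2R+1$ edges that leave ladder $i-1$ to the right, within distance $R$ of the height $jH+MR$, is open.
From the lowest of them we continue with a staircase with $k-1$ steps, which cannot leave the allowed range of heights.
Thus $g(k)\geq c\rho^k$, by Lemma \ref{l:staircase}(a).
Since $\log(1/t)=O(1/\delta)$ and $\EE(k_1\one_{\{k_1>M\}})=(1-\delta)^M(M+1/\delta)$, we obtain
\begin{equation}
\label{e:g}
\EE\Big(\log\frac1{g(k_1)}\Big)\leq\frac1\delta\log\frac1\rho+O(1).
\end{equation}

It remains to replace the sites by bonds.
We may realize the states of the sites by attaching to each site $x$ three independent Bernoulli variables $\zeta^{\leftarrow}_x,\zeta^{\rightarrow}_x,\zeta^{\uparrow}_x$, with means $1/2$, $1/2$ and $1-4\kappa$, and declaring $x$ good when at least one of them equals $1$.
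Call the edge $\{x,x+(0,1)\}$ open if $\zeta_x^\uparrow=1$.
Call the edge $\{x,x+(1,0)\}$ open if this bond is good and $\zeta^{\rightarrow}_x=\zeta^{\leftarrow}_{x+(1,0)}=1$.
The resulting law is the restriction of $\PP_{h,v}$ with $h_i=g(k_i)/4$ and $v_i=1-4\kappa$.
Along an infinite self-avoiding open path, each site except the first is incident to an open edge other than the one below it, and is therefore good.
Finally, $\alpha_n\leq\prod_{i=1}^n\big(32\kappa/g(k_i)\big)$.
By the law of large numbers, \eqref{e:kappa} and \eqref{e:g}, for almost every $\Lambda$,
\[
\limsup_{n\to\infty}\frac1n\log\alpha_n\leq\frac1\delta\Big(\log\frac1\rho-\gamma\Big)+O\big(\log(1/\delta)\big).
\]
This is negative for small $\delta$.
By Lemma \ref{l:presence}, the original lattice contains an infinite cluster with positive probability, and then $\PP^\Lambda_p(o\leftrightarrow\infty)>0$ by the FKG inequality.
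\end{proof}

\subsection{Proof of Theorem \ref{t:double}}
\label{s:proof3}

We rely on two known results about the model of Theorem \ref{t:double}.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} There are $r\in(0,1)$ and $p_0<1$ such that, if $\PP(\xi^x_0\geq n)=\PP(\xi^y_0\geq n)=r^n$ for all $n\in\Z_+$, then $o$ percolates with positive probability at $p=p_0$ \cite{Hoffman,HSST2}.
\item\label{K2} If $\xi^x_0$ is unbounded and $\EE(e^{c\xi^y_0})=\infty$ for every $c>0$, then for every $p<1$ the origin almost surely does not percolate \cite{HSST2}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:double}]
Suppose first that both variables are unbounded.
If (ii) fails, then there is no percolation by \ref{K2}, after exchanging the axes if necessary.
If (ii) holds, then for a large integer $K$ both $\lfloor\xi^x_0/K\rfloor$ and $\lfloor\xi^y_0/K\rfloor$ are stochastically smaller than the geometric law in \ref{K1}.
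Since $1+\xi\leq K(1+\lfloor\xi/K\rfloor)$ for $\xi\in\Z_+$, percolation occurs at $p=p_0^{1/K}$.

Suppose now that one variable is bounded, say $\xi^y_0\leq K$.
We must show that percolation occurs for some $p<1$ if and only if $\EE(\xi^x_0)<\infty$.
Put $\xi_i=1+\xi^x_i$.
In the quadrant, the model dominates \eqref{e:model} with parameter $p^{K+1}$.
So a finite mean is sufficient, by Theorem \ref{t:random}.

Assume then that $\EE(\xi_0)=\infty$, and fix $p\in(0,1)$.
We may raise the parameter of all the vertical edges to $p$.
Fix an environment in which the averages of the $\xi_i$ tend to infinity in both directions, as is almost surely the case.
By Lemma \ref{l:absence}, there is almost surely no infinite cluster in either of the two half-planes bounded by $\Gamma_0$.
The dual configuration to the right of $\Gamma_0$ is, up to a translation, distributed as $\PP_{h,v}$ with $h_i=1-p$ and $v_i=1-p^{\xi_{i+1}}$.
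For these parameters
\[
\alpha_n=p^{\xi_1+\dots+\xi_n}\Big(\frac{1+p}{1-p}\Big)^n,
\]
which is summable.
So Lemma \ref{l:presence} applies to it, and likewise to the dual configuration to the left of $\Gamma_0$.

Let $F_j$ be the event that the edge $\{(0,j),(0,j+1)\}$ is closed, and that each of the dual sites $(\pm\frac12,j+\frac12)$ starts an infinite dual path that does not cross $\Gamma_0$.
By independence, $F_j$ has positive probability.
Since vertical shifts are ergodic, almost surely $F_{j_1}$ and $F_{j_2}$ occur for some $j_1<0\leq j_2$.
On $F_j$, two consecutive visits of a self-avoiding open path to $\Gamma_0$ cannot lie on opposite sides of the height $j+\frac12$.
Indeed, the piece of path between them could not be the closed edge, so it would be an excursion away from $\Gamma_0$.
Together with a segment of $\Gamma_0$, this excursion would surround one of the sites $(\pm\frac12,j+\frac12)$, and would block its infinite dual path.
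Thus a self-avoiding open path from $o$ can meet $\Gamma_0$ only at heights in $(j_1,j_2]$.
If it were infinite, it would eventually remain in one half-plane, which we have ruled out.
\end{proof}

\end{document}
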